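# Arnold diffusion for a prescribed perturbation in the a priori stable case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $H_\varepsilon=h(I)+\varepsilon V(\varphi)$, where $h$ is convex and analytic and the perturbation $V$ is given in advance. In three degrees of freedom we prove a dichotomy for *every* trigonometric polynomial $V$. If $V$ has three independent harmonics, then for a generic $h$ and all small $\varepsilon>0$ the action changes, along some trajectory, by an amount independent of $\varepsilon$. Otherwise this happens for no $h$. In any dimension we give an explicit sufficient condition on an analytic $V$.

We first reduce the inner dynamics along a resonance to a circle map. We then show that an obstruction to diffusion produces many pairs of minimizing orbits with the same past and future. Finally, we exclude these pairs by changing only the integrable part.

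## 1. Introduction

This paper is about global instability in the *a priori stable* Hamiltonian
$$H_\varepsilon(I,\varphi)=h(I)+\varepsilon V(\varphi),\qquad \varphi\in\mathbb T^n=\mathbb R^n/\mathbb Z^n,\quad n\ge3,\tag{1}$$
when $V$ is prescribed.

Delshams and Schaefer [DS] proved diffusion for every member of an explicit family of perturbations of a pendulum and a rotor, assuming only that two Fourier coefficients do not vanish. They note that the problem is much harder when the pendulum is itself of size $\varepsilon$, because the splitting is then exponentially small. We obtain a criterion of the same kind in that setting. The price is that $h$ must be generic.

Fix a ball $\Omega\subset\mathbb R^n$, a complex neighbourhood of $\overline\Omega$ and an energy $E$. In the Banach space of bounded real analytic functions on that neighbourhood, let $\mathcal H$ be the open set of those $h$ with $h''>0$ on $\overline\Omega$ and $\min h<E<\min_{\partial\Omega}h$. For a unit vector $\omega$, let $I_h(\omega)$ be the point of $\{h=E\}$ with outer normal $\omega$. The *harmonics* of $V$ are the $k\ne0$ whose Fourier coefficient is nonzero.

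We say that $h$ *diffuses* if there are $\ell,\varepsilon_0>0$ such that, for **every** $0<\varepsilon<\varepsilon_0$, (1) has a trajectory of energy $E$ with $|I(T)-I(0)|\ge\ell$ for some $T$.

**Theorem 1.** *Let $V$ be any real trigonometric polynomial on $\mathbb T^3$.*

*(a) If the harmonics of $V$ span $\mathbb R^3$, every $h$ in a residual subset of $\mathcal H$ diffuses.*

*(b) Otherwise no $h\in\mathcal H$ diffuses.*

For the second result, let $\Lambda\subset\mathbb Z^n$ be a primitive lattice of rank $n-2$ and let $\Pi=\Lambda^\perp$. The part of $V$ with harmonics in $\Lambda$ is a function $Z$ on $\mathbb T^{n-2}$.

**Theorem 2.** *Let $V$ be real analytic, with harmonics generating $\mathbb Z^n$. Assume that $Z$ has a unique global maximum and that it is non-degenerate.*

*(a) If $\nabla V$ does not vanish identically on any translate of the subtorus tangent to $\Pi$, every $h$ in a residual subset of $\mathcal H$ diffuses.*

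*(b) Let $V$ be a trigonometric polynomial and $\mathcal J$ a closed arc of unit vectors of $\Pi$, with endpoints $\omega_\pm$. Assume that no harmonic outside $\Lambda$ is orthogonal to a vector of $\mathcal J$, and that $\nabla V$ does not vanish identically on any line with direction in $\mathcal J$. Then for a residual set of $h$, any $\varrho>0$ and all small $\varepsilon>0$, there is a trajectory of energy $E$ with*
$$|I(0)-I_h(\omega_-)|<\varrho,\qquad |I(T)-I_h(\omega_+)|<\varrho .$$

**Remark.** Part (b) applies to the full potential of [DS],
$$V=\cos q\,(1+a_{00}+a_{10}\cos\varphi+a_{01}\cos s),\qquad a_{10}a_{01}(1+a_{00})\neq0,$$
regarded as a perturbation of three rotors. Any closed arc with $\omega_q=0$ and $\omega_\varphi\omega_s\ne0$ is allowed. It also applies to $\sum a_i\cos2\pi\varphi_i$ with all $a_i\neq 0$. This last system is integrable for $h=|I|^2/2$, so some $h$ must be excluded. The theorems do not decide the question for an individual $h$, and they give no time of diffusion.

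Let us place these results. Arnold's example [A64] has a second small parameter. For generic *a priori unstable* systems see [CY, DLS, T], and in the analytic category [CL, DZ]. Gelfreich and Turaev [GT] proved analytic genericity in the presence of a transverse homoclinic cylinder. For convex *a priori stable* systems, diffusion was proved in [BKZ, C, KZ, CX]. Those results concern smooth perturbations in a cusp-residual set, and their proofs add a perturbation adapted to the homoclinic orbits. They say nothing about a given trigonometric polynomial. Here $V$ is never modified, everything is analytic, and no small $\varepsilon$ is excluded.

We work in the variational framework of Mather [M], Fathi [F] and Bernard [B]. The main obstruction is an invariant two-torus with an unbounded connected family of minimizing homoclinic orbits. We remove it in three steps.

1. Such a family contains infinitely many *twins*, that is, pairs of orbits with the same asymptotic orbits (Section 3.2).
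2. For almost every $h$, functions of $I$ alone distinguish any two trajectories, up to a symmetry of $V$ (Lemma 10).
3. Many distinguishable twins force very accurate coincidences in a finite-time variational problem, and almost no $h$ has these (Lemma 11).

A trigonometric polynomial need not have a usable first-order resonance. In Section 2 we find one of high order.

The cone estimates in Section 3.1 are in the spirit of [BKZ], and the use of double covers comes from [CP, B]. The construction in Section 4.2 is a version of those in [M, CY, LC]. The use of concavity in Lemma 11 goes back to Mañé and to [BC].

## 2. The system

Until Section 5 the harmonics of $V$ generate $\mathbb Z^n$. When they span $\mathbb R^n$, this is arranged by replacing $\mathbb Z^n$ with the period lattice of $V$. Then $V$ has no translation symmetry, and at most one symmetry $\varphi\mapsto a-\varphi$. If it has one, $(I(-t),a-\varphi(-t))$ is a trajectory whenever $(I(t),\varphi(t))$ is, and we call it the *mirror image*. Orbits are identified up to time shifts.

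Residuality is a local property, so we work near a fixed $h_*\in\mathcal H$. Extend $h_*$ from a neighbourhood of $\{h_*\le E\}$ to a uniformly convex function on $\mathbb R^n$ with bounded derivatives of order at least two. Replace $h$ by $h_*+\vartheta\,(h-h_*)$, where the cut-off $\vartheta$ equals $1$ near $\{h_*\le E\}$. Fix $\varepsilon_1$ so small that, for $\varepsilon\le\varepsilon_1$, the energy surface is unchanged and $E>\min h+\varepsilon\max|V|$.

### 2.1. Minimizing orbits

Let $L$ be the Lagrangian and $\mathcal A(\gamma)=\int(L+E)\,dt$. For $q,q'\in\mathbb R^n$, let $d(q,q')$ be the least value of $\mathcal A$ on curves from $q$ to $q'$ of any duration. It is attained on a trajectory of energy $E$ and duration $O(|q-q'|)$. Mather's function $\alpha$ is convex and $\alpha=h+O(\varepsilon)$. Put $\mathcal S=\{\alpha=E\}$.

Let $c\in\mathcal S$ and $U(q)=c\cdot q+{}$periodic. The *excess* of a curve $\gamma$ from $q$ to $q'$ is $\mathcal A(\gamma)-U(q')+U(q)$. The function $U$ is *dominated* if all excesses are non-negative, and curves of zero excess are *calibrated*. It is a *backward (forward) solution* if, in addition, every point is the end (start) of a calibrated half-orbit.

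The *Mañé set* consists of the complete orbits calibrated by some such $U$. The *Aubry set* consists of those calibrated by all of them. We use the following standard facts [F, CP, B].

- **(W1)** Solutions are equi-Lipschitz, and limits of solutions are solutions. Calibrated half-orbits converge to the Aubry set. Let
$$B_c(q,q')=\lim_{R\to\infty}\ \inf_{z\in\mathbb Z^n,\,|z|\ge R}\big(d(q,q'+z)-c\cdot z\big).$$
The limit is locally uniform, $B_c(q,\cdot)$ is a backward solution, and $-B_c(\cdot,q')$ is a forward solution.
- **(W2)** The Aubry set is partitioned into compact connected invariant *static classes*. A Mañé orbit outside it goes from one class to another, and is calibrated by $B_c(q,\cdot)$ for $q$ in the first. If there is one class, backward and forward solutions are each unique up to constants, and the Mañé and Aubry sets coincide. If there are exactly two, some Mañé orbit joins them.
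- **(W3)** The Aubry set of a finite cover is the preimage of the Aubry set.

If $\gamma$ is a complete calibrated orbit, varying it on $[-1,0]$ and on $[0,1]$ gives
$$|U(\gamma(0)+a)-U(\gamma(0))-I(0)\cdot a|\le C|a|^2 .\tag{2}$$
So two orbits calibrated by $U$ do not cross. Moreover, if they pass at distance $|a|$, one can *jump* from one to the other with excess $O(|a|^2)$, along a curve that is $O(|a|)$-close to the first in $C^1$.

### 2.2. Normal forms along a resonance

Call $c\in\mathcal S$ *$\delta$-normal* if there are coordinates $\Theta=(y,x)\in\mathbb T^{n-2}\times\mathbb T^2$, a periodic function $S$ and $\lambda>0$ such that the substitution
$$I=c+\nabla S(\varphi)+\lambda\,(\partial\Theta/\partial\varphi)^{T}P,\qquad P=(P_y,P_x),$$
gives $H_\varepsilon=\text{const}+\lambda^2(\nu\cdot P+K(\Theta,P))$. We require $\nu\in\{0\}\times\mathbb R^2$, $|\nu|\ge1/\delta$, and:

- **(N1)** $C^{-1}\le\partial_P^2K\le C$ everywhere, and $|\partial_\Theta K|\le C(1+|P|^2)$ on the energy surface.
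- **(N2)** On $|P|\le1$, $K$ is $\delta$-close in $C^2$ to $\frac12A(P,P)+Z(y)$.

Here $A>0$, and $Z$ has a unique, non-degenerate maximum at $0$. Both range in compact families which, like $C$, are independent of $\delta$. In the time $\lambda t$ the system is governed by $\nu\cdot P+K$, and calibrated curves remain calibrated.

**Lemma 3.** *Let $V=Z+V_1+V_2$, with $Z$ as in Theorem 2. Suppose that $V_1$ is a trigonometric polynomial with zero mean and no harmonic orthogonal to a vector of the arc $\mathcal J\subset\Pi$, and that $\|V_2\|_{C^2}\le\delta/2$. For small $\varepsilon$ and $h$ near $h_*$ there is a continuous family of $\delta$-normal classes $c(\omega)=I_h(\omega)+O(\varepsilon)$, $\omega\in\mathcal J$, with $\lambda=\sqrt\varepsilon$ and $S=O(\varepsilon)$.*

*Proof.* Take affine coordinates adapted to $\Lambda$. If $\nabla h(c)$ is a positive multiple of $\omega$, solve $\nabla h(c)\cdot\nabla S=-\varepsilon V_1$. Taylor's formula gives (N1), and $K=\frac12h''(c)(P,P)+Z+V_2+O(\sqrt\varepsilon)$.

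The subgradients of $\alpha$ are within $O(\sqrt\varepsilon)$ of $\nabla h$. Hence $\alpha$ increases strictly along the curve of such $c$, and takes the value $E$ exactly once. ∎

Now let $n=3$ and let $V$ be a trigonometric polynomial. Let $V_0$ be $V$ minus its mean, and write $[\,\cdot\,]_k$ for Fourier coefficients. Let $\|\cdot\|$ be the norm whose unit ball is the convex hull of the harmonics.

**Lemma 4.** *There are $m\ge5$ and a primitive $k\in\mathbb Z^3$ with $\|k\|>m/2$ and $[V_0^m]_k\neq0$.*

*Proof.* Let $a$ be a vertex of the unit ball. As a Laurent polynomial, $V_0=v_aw^a(1+R(w))$, and the exponents of $R$ lie in an open half-space. So the coefficient of $w^\kappa$ in $(1+R)^m$ is a polynomial $p_\kappa(m)$.

Let $n_0$ be the greatest common divisor of the entries of $a$. We claim that $p_\kappa\not\equiv0$ for some $\kappa$ that is not parallel to $a$ and is divisible by no prime factor of $n_0$.

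Write the indicator function of the last condition as $\sum_\zeta c_\zeta\zeta^\kappa$, where $\zeta$ runs over triples of $n_0$-th roots of unity. Its mean $c_1$ is positive. Choose $b\perp a$ such that the derivation $\partial w^\kappa=(b\cdot\kappa)w^\kappa$ does not annihilate $R$. If the claim fails, then
$$\sum_\zeta c_\zeta\,(1+R(\zeta w))^{m-1}(\partial R)(\zeta w)=0\qquad\text{for all }m\ge1 .$$
The harmonics generate $\mathbb Z^3$ and $\zeta^a=1$, so $R(\zeta w)\not\equiv R(w)$ for $\zeta\ne1$. A Vandermonde determinant then gives $c_1\partial R=0$, a contradiction.

A prime dividing $k=ma+\kappa$ divides $a\times\kappa\neq0$ and does not divide $a$. Each such prime excludes at most one residue class of $m$. So $k$ is primitive for infinitely many $m$. For large $m$ we have $p_\kappa(m)\ne0$ and $\|k\|\ge m-\|\kappa\|>m/2$. ∎

**Lemma 5.** *Every non-empty open subset of $\mathcal H$ contains an $h_*$ with the following property. There is an arc $\mathcal J\subset\Pi=k^\perp$, around an irrational direction, such that for $h$ near $h_*$, any $\delta$ and small $\varepsilon$, there is a continuous family of $\delta$-normal classes $c(\omega)=I_h(\omega)+O(\varepsilon)$, $\omega\in\mathcal J$. Moreover $\lambda=o(\varepsilon)$ and $S=\varepsilon S_1+O(\varepsilon^2)$, where $S_1$ has the same harmonics as $V$.*

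*Proof.* We use Lindstedt series. Suppose that $\bar\omega=\nabla h(\bar I)\in\Pi$, and that the only $l$ with $\|l\|\le m$ and $l\cdot\bar\omega=0$ are $0,\pm k$. Since $\|2k\|>m$, this holds near any irrational direction of $\Pi$. Put $r=\lfloor m/2\rfloor$ and look for
$$c=\bar I+\sum_{j\le r}\varepsilon^jc_j,\qquad S=\sum_{j\le m}\varepsilon^jS_j,\qquad \varphi=\Theta+\sum_{j\le r}\varepsilon^jY_j(\Theta)$$
such that
$$h(c+\nabla S)+\varepsilon V=\text{const}+\sum_{j\le m}\varepsilon^j\,2\operatorname{Re}\big(z_je^{2\pi ik\cdot\varphi}\big)+O(\varepsilon^{m+1}),$$
$$\nabla h(c+\nabla S)=(\partial\varphi/\partial\Theta)\,\bar\omega+O(\varepsilon^{r+1}).$$

By induction, the terms of order $j$ have harmonics of norm at most $j$. The first equation determines $z_j$ and $S_j$, which we take without resonant harmonics. The mean of the second determines $c_j$, and its other harmonics determine $Y_j$. These are non-resonant because $r<\|k\|$. In particular $c_1=0$ and $\bar\omega\cdot\nabla S_1=-V_0$.

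Each $z_j$ is a rational function of $\bar\omega\in\Pi$ and of the higher derivatives of $h$ at $\bar I$. The $m$-th derivative enters $z_m$ only through $D^mh(\nabla S_1,\dots,\nabla S_1)/m!$. So adding $t\,(\bar\omega\cdot(I-\bar I))^m$ to $h$ changes $z_m$ by $(-1)^mt\,[V_0^m]_k$. By Lemma 4, $z_m\not\equiv0$.

Let $m_0\le m$ be the first index with $z_{m_0}\not\equiv0$. Then $m_0\ge\|k\|>2$. Adding a small polynomial that vanishes at a point $\bar I$ of $\{h=E\}$, we obtain $h_*$ for which $\bar\omega$ is an irrational direction of $\Pi$ and $z_{m_0}\ne0$.

Take $\lambda=\varepsilon^{m_0/2}$ and make an affine change of $\Theta$ so that $y=k\cdot\Theta+\text{const}$. Since $\varepsilon^{r+1}=o(\lambda)$, Taylor's formula gives (N1) and
$$K=\tfrac12h''(\bar I)(P,P)+2|z_{m_0}|\cos2\pi y+o(1).$$
We adjust the length of $\bar\omega$ so that $c\in\mathcal S$, as in Lemma 3. ∎

## 3. The inner and the outer dynamics

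In this section $c$ is one of the classes of Lemma 3 or Lemma 5, with $\delta$ small, and time is rescaled by $\lambda$. We write $\Gamma\subset\mathbb Z^n$ for the rank two lattice of translations in $x$.

### 3.1. Inner dynamics

**Proposition 6.** *There are $\kappa>0$ and $\delta_1\ge\delta$, with $\delta_1\to0$ as $\delta\to0$, such that the Mañé set lies in $\{|y|+|P|\le\delta_1/2\}$.*

*Consider two orbits calibrated by the same function, on $\mathbb T^n$ or on a double cover. If they stay in the same lift of $\{|y|+|P|\le\delta_1\}$ during $[t-\tau,t+\tau]$, their difference at time $t$ satisfies*
$$|\Delta\Theta|+|\Delta P|\le C|\Delta x|+Ce^{-\kappa\tau},\qquad |\Delta x'|\le\tfrac\kappa4|\Delta x|+Ce^{-\kappa\tau},\tag{3}$$
*where $C$ may depend on $\delta$.*

*Proof. Localization.* Let $w=\Theta'-\nu$, and let $\mathcal L(\Theta,w)$ be $Z(0)$ plus the Legendre transform of $K$. By (N1) and (N2),
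$$C^{-1}(|w|^2+|y|^2)-C\delta\le\mathcal L\le C(|w|^2+|y|^2+\delta).$$

Put $D=\delta^{-1/2}$, and consider a Mañé orbit on an interval of length between $D$ and $4D$, with end values $y_\pm$. Compare it with a curve that brings $y$ to $0$ in unit time, keeps it there and returns in unit time, while $x$ moves with constant velocity $\nu+O(1/D)$. This gives
$$\int(|w|^2+|y|^2)\le C\big(|y_-|^2+|y_+|^2+\sqrt\delta\big).\tag{4}$$

So every interval of length $D$ contains a time with $|y|^2\le C\sqrt\delta$. Using such times as endpoints, the integral is $O(\sqrt\delta)$ around any time. Since $|y'|\le|w|$, $|P|\le C(|w|+\delta)$ and $|P'|\le C(1+|P|^2)$, both $y$ and $P$ are uniformly small.

In a double cover the same comparison bounds the integral by $C$. So $P$ is bounded on the Mañé set of the cover.

*Momenta.* Now put $D=\delta_1^{-1/2}$. Vary an orbit so that its position at time $t$ moves by $(a,b)$, with $|a|$ small and $|b|\le1$. Spread the variation $a$ of $y$ over unit time, and the variation $b$ of $x$ over time $D$. The second derivatives of $\mathcal L$ involving $x$ are $O(\delta_1)$. So the error in (2) improves to
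$$C|a|^2+C(D^{-1}+\delta_1D)|b|^2\le C\big(|a|^2+\sqrt{\delta_1}\,|b|^2\big)=:e(a,b).$$

Apply this at the first orbit with displacements $\Delta\Theta$ and $\Delta\Theta+v$, and at the second with displacement $v$. We get $|\Delta P\cdot v|\le C(e(\Delta\Theta)+e(v))$. Take $v=(a,0)$ with $|a|=|\Delta\Theta|$, and then $v=(0,b)$ with $|b|=\delta_1^{-1/4}|\Delta\Theta|$. This gives
$$|\Delta P_y|\le C|\Delta\Theta|,\qquad|\Delta P_x|\le C\delta_1^{1/4}|\Delta\Theta| .$$
When $|\Delta\Theta|>\delta_1^{1/4}/2$ these bounds are trivial.

*Cones.* For $\zeta=(\Delta y,\Delta P_y)$, Hamilton's equations now give
$$\zeta'=M\zeta+O(\delta_1^{1/4})(|\zeta|+|\Delta x|),\qquad \Delta x'=O(|\zeta|)+O(\delta_1^{1/4})|\Delta x| .$$
The matrix $M$ is hyperbolic, because $A>0$ and $Z''(0)<0$. Split $\zeta=\zeta_++\zeta_-$ and use adapted norms with rate $2\kappa$.

Fix a small $\eta>0$ and put $\Psi=|\zeta_+|-|\zeta_-|/3-\eta|\Delta x|/3$. If $\delta_1$ is small, then $\Psi'\ge\kappa\Psi$ while $\Psi>0$. Also $\Psi\le|\zeta_+|$ is bounded above. So if $|\zeta_+|\ge\max(|\zeta_-|,\eta|\Delta x|)$ at time $t$, then $|\zeta_+|\le3\Psi\le Ce^{-\kappa\tau}$.

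Reversing time handles $\zeta_-$. Hence $|\zeta_\pm|\le\eta|\Delta x|+Ce^{-\kappa\tau}$, and (3) follows. ∎

Choose integer coordinates $x=(x_1,x_2)$ in which $x_2$ increases near the Mañé set, and call $\{x_2=0\}$ *the section*. By (3), the orbits calibrated by a given $U$ form a Lipschitz graph over a closed set of values of $x$. Their return map to the section preserves the cyclic order of $x_1$. Its rotation number $\rho$ does not depend on $U$, since every $U$ calibrates the Aubry set.

If $\rho$ is irrational, there is only one minimal set, hence only one static class. Thus one of the following cases occurs.

- **(I)** The Mañé set misses some value of $x_1$ on the section.
- **(II)** $\rho$ is rational and the Mañé set has infinitely many orbits.
- **(III)** $\rho$ is irrational and the Aubry set is a torus $\mathcal T$, a graph over all of $\mathbb T^2$.

Call two orbits *twins* if they are calibrated by the same function and their successive crossings of the section are at summable distances, both in the past and in the future. The indices may be shifted separately at the two ends.

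In case (II), **either infinitely many Mañé orbits are closed, or infinitely many are mutually twins.** Indeed, finitely many closed orbits cut the circle into finitely many intervals. Infinitely many other orbits then cross the same interval in the same direction, under the iterate of the return map that fixes its endpoints. By (W2) they are calibrated by one function. They all meet one fundamental domain of that iterate, and the images of this domain have summable lengths.

In case (III), let $g$ be the lifted return map. Let $\xi$ be its monotone semiconjugacy to the rotation, so that $\xi(u+1)=\xi(u)+1$ and $\xi\circ g=\xi+\rho$.

**Lemma 7.** *Let $Q$ be the denominator of a convergent of $\rho$. Any two points of $\mathcal T$ on the section are joined by at most $2Q$ returns along $\mathcal T$ and one jump of size $O(1/Q)$.*

*Proof.* Call the points $u,u'$. The numbers $j\rho$, $0\le j<Q$, are within $1/Q$ of the points of the uniform grid of step $1/Q$, one for each. So for some $j<Q$, the arc between $g^j(u)$ and $g^{-Q}(u')$ has $\xi$-length at most $2/Q$. Its first $Q$ iterates cover each point a bounded number of times. One of them therefore has length $O(1/Q)$, and we jump across it. ∎

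### 3.2. Outer dynamics: homoclinic orbits and twins

Assume case (III), and let $U$ be the backward solution. Take the double cover in which $y_1$ is defined modulo $2$. By (W2) and (W3), its Aubry set has two static classes, the lifts $\mathcal T_0$ and $\mathcal T_1$ of $\mathcal T$.

Let $b>0$ be the infimum of the excess of curves from $\mathcal T_0$ to $\mathcal T_1$. By symmetry it is the same in the opposite direction. Let $\widehat U$ be the barrier of the cover based at a point of $\mathcal T_0$, normalized to equal $U$ on $\mathcal T_0$. Then $\widehat U=U+b$ on $\mathcal T_1$.

The complete $\widehat U$-calibrated orbits outside the Aubry set are exactly the curves from $\mathcal T_0$ to $\mathcal T_1$ with total excess $b$. They exist by (W2). We call their projections *minimal homoclinics*.

Each of them is outside a given neighbourhood of the Aubry set only during a time interval of uniformly bounded length. Otherwise a limit would split into two such orbits, with total excess at least $2b$.

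Normalize time by $\int t\,\psi(\gamma(t))\,dt=0$, where $\psi\ge0$ is continuous and vanishes exactly on $\{|y|\le2\delta_1\}$. The normalized orbits form a compact set. The map $\gamma\mapsto\gamma(0)$ identifies their lifts with a closed periodic set $\mathcal X\subset\mathbb R^n$.

**Asymptotic orbits.** For $\gamma\in\mathcal X$, let $\gamma_s$ be the orbit on the limiting lifted torus that has the same $x$ as $\gamma$ at time $s$. Integrating (3) backwards from $s$ gives $|\gamma_s(t)-\gamma(t)|\le Ce^{-\kappa t}$ for large $t\le s$.

Letting $s\to\infty$, we obtain an orbit on the torus which $\gamma$ approaches at rate $\kappa$. It is unique, because orbits on the torus approach each other at rate at most $\kappa/4$. By uniqueness and the uniform bounds, it depends continuously on $\gamma$. The same holds in the past.

**Lemma 8.** *Assume the hypothesis of Theorem 2(b) on critical lines in the setting of Lemma 3, and take $\mathcal J$ short in the setting of Lemma 5. For small $\varepsilon$, no closed Mañé orbit has constant action. In case (III), every minimal homoclinic takes a value of $I$ that is not taken on $\mathcal T$.*

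*Proof.* An orbit with constant action is a line of critical points of $V$, with direction close to $\mathcal J$. In the first setting this is excluded by hypothesis and compactness. In the second, $\|k\|>2$ implies that the harmonics of $V$ have distinct nonzero frequencies along the line. So $V$ is not constant on it.

For the second claim, consider first Lemma 3, where $I=c+\sqrt\varepsilon P+O(\varepsilon)$. If the claim fails, then $|P|\le2\delta_1$ along the homoclinic, so $y'=O(\delta_1)$. This orbit crosses a fixed small sphere $|y|=r_0$ on which $\nabla Z\ne0$. There $P_y'=-\nabla Z(y)+O(\delta_1)$ for a unit of time, which is a contradiction.

In the setting of Lemma 5 we have $I=c+\varepsilon\nabla S_1(\varphi)+o(\varepsilon)$ on $\mathcal T$ and on the homoclinics. Moreover $y=o(1)$ on $\mathcal T$.

By the Cauchy–Binet formula, $\det S_1''$ is a sum of nonzero monomials, one for each independent triple of harmonics. For a generic linear weight, the greedy algorithm gives a unique heaviest triple. So $\det S_1''\not\equiv0$, and $\nabla S_1(\mathbb T^3)$ has interior. Hence $\nabla S_1$ maps some closed ball off the null set $\nabla S_1(\{y=0\})$.

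A homoclinic takes every value of $y$. Over any bounded interval of the original time it follows, up to $o(1)$, a line with direction in $\mathcal J$. If $\mathcal J$ is a short enough arc around an irrational direction, the homoclinic therefore enters that ball. ∎

**Proposition 9.** *If $\mathcal X$ has no bounded component, there are infinitely many pairs of distinct minimal homoclinics that are twins and are not mirror images of each other.*

*Proof.* The orbits of one component join the same two lifts $\mathcal T_-$ and $\mathcal T_+=\mathcal T_-+z_0$. Let $\mathcal X'\subset\mathcal X$ consist of all orbits joining these lifts. It is compact modulo $\Gamma$.

Regard $\xi$ as a function on the orbits of $\mathcal T_-$, and transport it to $\mathcal T_+$ by $z_0$. Let $X(\gamma)$ and $Y(\gamma)$ be its values on the past and future asymptotic orbits of $\gamma$. The map $F=(X,Y)$ is continuous, and
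$$F(\gamma+z)=F(\gamma)+(\iota(z),\iota(z)),\qquad z\in\Gamma,$$
where $\iota$ is an isomorphism from $\Gamma$ onto the dense group $G=\mathbb Z+\rho\mathbb Z$. In particular $Y-X$ is bounded.

If $F(\gamma)-F(\gamma')\in G^2$, then $\gamma$ and $\gamma'$ are twins. Indeed, at each end, after a translation, their asymptotic orbits coincide or bound a wandering interval of $g$.

Suppose that $\gamma'(t)=a-\gamma(t_0-t)$ is a mirror image in $\mathcal X'$. The reflection $q\mapsto a-z_0-q$ preserves $\mathcal T_-$. The sum of $\xi$ and its reflection is a continuous first integral on $\mathcal T$, so it is a constant $C_0$, determined modulo $G$. Thus
$$X(\gamma')=C_0-Y(\gamma),\qquad Y(\gamma')=C_0-X(\gamma).\tag{5}$$

An unbounded component contains an increasing sequence of continua $\mathcal K_j$ whose diameters tend to infinity. We distinguish three cases.

*Some $F(\mathcal K_j)$ is not contained in a line.* The sum of two plane continua that have non-parallel chords has non-empty interior [BJJ]. So $F(\mathcal K_j)-F(\mathcal K_j)$ contains infinitely many points of $G^2$ off the diagonal. The corresponding twins have different values of $Y-X$. They are therefore distinct modulo $\Gamma$ and, by (5), are not mirror images. Each homoclinic has finitely many lifts in $\mathcal K_j$, so we obtain infinitely many pairs.

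*The union of the $F(\mathcal K_j)$ is an unbounded subset of a line.* The slope must be $1$. Fix $j$ such that $F(\mathcal K_j)$ is a non-degenerate segment. Choose a small $t\in G$ outside the finite set of values $\iota(z)$ for which $\mathcal K_j$ meets $\mathcal K_j+z$.

For all $u$ in an interval there are $\gamma,\gamma'\in\mathcal K_j$ with $X(\gamma)=u$ and $X(\gamma')=u+t$. They are distinct twins. By (5) they are mirror images for at most countably many $u$.

*The union is a bounded subset of a line.* We claim that $F$ has arbitrarily large fibres. This is clear if $F$ is constant on a non-degenerate continuum.

Otherwise, by compactness modulo $\Gamma$, the diameters of the images of continua of diameter at least $1$ have a positive lower bound. For large $j$, $\mathcal K_j$ contains arbitrarily many disjoint such continua. Their images are subsegments of a fixed segment, so many of them overlap.

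The points of a fibre are twins and are distinct modulo $\Gamma$. Each has at most one mirror image. ∎

## 4. Arnold diffusion

### 4.1. Two generic properties of the integrable part

Fix $h_0$ near $h_*$ and consider $h=h_0+\sum_\beta t_\beta b_\beta I^\beta$. The $t_\beta$ are independent and uniform in $[-1,1]$, and the $b_\beta>0$ are small and decrease rapidly. "Almost every $h$" refers to this measure. A property that holds almost everywhere for all such choices holds on a dense set.

**Lemma 10.** *For almost every $h$ and all $\varepsilon\in(0,\varepsilon_1]$, two orbits of energy $E$ whose action curves share a non-trivial arc are equal or are mirror images.*

*Proof.* Let $\varphi$ and $\tilde\varphi$ be their angles. On a subarc where $\dot I\ne0$ for both, parametrize the second orbit by the time of the first. Put
$$\sigma=\frac{\nabla V(\varphi)\cdot\nabla V(\tilde\varphi)}{|\nabla V(\tilde\varphi)|^2},\qquad \mathcal G=\nabla V(\varphi)-\sigma\nabla V(\tilde\varphi),\qquad D_v=v\cdot\partial_\varphi+\sigma\,v\cdot\partial_{\tilde\varphi}.$$
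We work on the open set where $\sigma$ is defined and nonzero. Along the subarc we have $\mathcal G=0$ and
$$\tfrac{d}{dt}(\varphi,\tilde\varphi)=D_{\nabla h(I)},\qquad\dot I=-\varepsilon\nabla V(\varphi).\tag{6}$$

*Step 1.* Let $f(\varphi,\tilde\varphi)$ be analytic and put $Df=(D_{e_i}f)_i$. The $j$-th derivative of $f$ along (6) is
$$f_j=D^jh(I)(Df,\dot I,\dots,\dot I)+\text{terms involving only lower derivatives of }h .$$
Where $Df\ne0$, the map $(f_1,\dots,f_{3n+2})$ is therefore a submersion in the coefficients of a polynomial of degree $3n+2$ added to $h$.

There are only $3n+1$ variables $(\varphi,\tilde\varphi,I,\varepsilon)$. By parametric transversality, for almost every $h$ this map has no zero with $Df\ne0$. So if $f$ vanishes on an arc of a solution of (6), then $Df$ does too.

Apply this to the countably many iterated derivatives of the components of $\mathcal G$. They all vanish at a point $(\varphi_0,\tilde\varphi_0)$ of our subarc. By analyticity they vanish on the set $\mathcal R$ of points reached from it by successively following fields $D_v$ with constant $v$.

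*Step 2.* On $\mathcal R$,
$$0=D_v\mathcal G=V''(\varphi)v-\sigma^2V''(\tilde\varphi)v-(D_v\sigma)\nabla V(\tilde\varphi).$$
The Hessians are symmetric, so $D_v\sigma=\beta\,\nabla V(\tilde\varphi)\cdot v$ for some scalar function $\beta$.

Suppose that $\beta\ne0$ at a point of $\mathcal R$. We have
$$[D_u,D_v]=\big((D_u\sigma)v-(D_v\sigma)u\big)\cdot\partial_{\tilde\varphi}.$$
At nearby points of $\mathcal R$, these brackets give every field $v\cdot\partial_{\tilde\varphi}$ with $v\perp\nabla V(\tilde\varphi)$. They annihilate $\mathcal G$, so $V''(\tilde\varphi)v$ is parallel to $\nabla V(\tilde\varphi)$ for all such $v$.

The $\tilde\varphi$-components of these points fill an open set, and there the level sets of $V$ are pieces of hyperplanes. By analyticity $V$ is constant on the whole hyperplanes, which must then be parallel. So $V$ depends on one linear form, which is excluded.

Hence $\beta=0$ and $\sigma$ is constant on $\mathcal R$. Thus $\nabla V(\varphi_0+v)=\sigma\nabla V(\tilde\varphi_0+\sigma v)$ for small $v$, and so for all $v$. Comparing maxima of $|\nabla V|$ gives $\sigma=\pm1$. Comparing maxima of $V$ gives $V(\varphi_0+v)=V(\tilde\varphi_0\pm v)$. The sign $+$ makes the orbits equal, and the sign $-$ makes them mirror images. ∎

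Put $N=9n+4$. Let $W=(W_1,\dots,W_N)$ be polynomials in $I$ with rational coefficients, multiplied by the cut-off $\vartheta$. For a curve $\gamma$, put $[\gamma]=\int W(\partial_vL(\gamma,\dot\gamma))\,dt\in\mathbb R^N$. Its *$c$-action* is $\mathcal A(\gamma)-\int c\cdot\dot\gamma\,dt$.

**Definition.** Let $m\in\mathbb N$ and $0<s<1$. Consider a family of curves with duration in $[1/m,m/s]$: either all closed curves in $\mathbb T^n$, or all curves with given endpoints in $\mathbb T^n$ or in a double cover.

We say that $h$ has a *$(W,m)$-tie at scale $s$* if, for some such family, some $\varepsilon\in[1/m,\varepsilon_1]$ and some $|c|\le m$, the family contains $N$ pairs $(\gamma_j,\gamma_j')$ such that:

- each of these curves has $c$-action less than the infimum over the family plus $ms^2$;
- the matrix with rows $[\gamma_j]-[\gamma_j']$ has all its singular values greater than $1/m$.

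**Lemma 11.** *For almost every $h$, there is no $(W,m)$ with ties at infinitely many scales $s=2^{-j}$.*

*Proof.* Fix $W$, $m$ and the type of family. Consider $h+\mu\cdot W$, with $\mu$ in a small cube of $\mathbb R^N$. Constants below do not depend on $s$.

The infimum of the $c$-action is $C/s$-Lipschitz in $(\varepsilon,c)$ and $C$-Lipschitz in the endpoints. Replace $(\varepsilon,c)$ by a point of a grid of step $s^3$, and the endpoints by points of a grid of step $s^2$. This changes the infimum by $O(s^2)$. There are $O(s^{-9n-3})$ choices of grid data. Fix one, and call the infimum $f(\mu)$.

The Lagrangian satisfies $\partial_\mu L=-W(\partial_vL)$, and $\partial_\mu^2L$ is bounded. Suppose that $h+\mu\cdot W$ has a tie close to the chosen data. Using one of its curves $\gamma$ as a competitor gives, for all $\mu'$,
$$f(\mu')\le f(\mu)-[\gamma]\cdot(\mu'-\mu)+C_1s^{-1}|\mu'-\mu|^2+Cs^2 .$$
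So $\tilde f=f-C_1s^{-1}|\cdot|^2$ satisfies
$$\tilde f(\mu')\le\tilde f(\mu)+p\cdot(\mu'-\mu)+Cs^2\qquad\text{for all }\mu',\tag{7}$$
with $p=-[\gamma]-2C_1s^{-1}\mu$.

The set of $p$ satisfying (7) is convex. Averaging the $N$ segments given by the pairs, we see that it contains a ball of radius $1/(2Nm)$ inside $\{|p|\le C/s\}$. It therefore contains one of $O(s^{-N})$ fixed balls of radius $1/(4Nm)$.

Suppose that two parameters $\mu,\mu'$ share one of these balls. Add their inequalities (7), using opposite points of the ball in the direction of $\mu'-\mu$. This gives $|\mu-\mu'|\le Cs^2$. So the set of $\mu$ with a tie at scale $s$ has measure at most
$$C\,s^{-9n-3}\,s^{-N}\,s^{2N}=Cs .$$

Having a tie at a given scale is an open condition on $h$, hence a measurable one. The Borel–Cantelli lemma and Fubini's theorem finish the proof, since there are countably many $(W,m)$. ∎

We call $h$ *regular* if it satisfies the conclusions of Lemmas 10 and 11. Regular $h$ are dense.

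### 4.2. Connecting orbits

Let $\mathcal D\subset\mathbb R^n\times\mathbb R^n$ be compact. Let $U$ be a backward solution of class $c$, and $U'$ a forward solution of class $c'$. A *passage* is a curve $\gamma:\mathbb R\to\mathbb R^n$ with marked times $t\le t'$ such that:

- $(\gamma(t),\gamma(t'))$ minimizes $\Phi(q,q')=U(q)+d(q,q')-U'(q')$ on $\mathcal D$;
- $\gamma$ is calibrated by $U$ before $t$, realizes $d$ on $[t,t']$, and is calibrated by $U'$ after $t'$.

We say that $\mathcal D$ *links* $c$ to $c'$ if, for all $U$ and $U'$, every passage has times $s\le s'$ with $(\gamma(s),\gamma(s'))\in\operatorname{int}\mathcal D$. A class is *passable* if some $\mathcal D$ links it to itself.

**Proposition 12.** *If $c_-$ and $c_+$ lie in a connected set of passable classes of $\mathcal S$, there is a trajectory of energy $E$ going from the Aubry set of $c_-$ to that of $c_+$.*

*Proof.* By (W1), limits of passages are passages. So a set linking $c$ to itself also links any two classes of $\mathcal S$ close to $c$. By connectedness there are classes $c_-=c_0,\dots,c_M=c_+$ and sets $\mathcal D_i$ linking $c_{i-1}$ to $c_i$.

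Put
$$d_i^R(q,q')=\min_{R\le|z|\le R'}\big(d(q,q'+z)-c_i\cdot z\big),$$
where $R'=R'(R)$ is so large that $d_i^R\to B_{c_i}$ locally uniformly. Take a backward solution $U_-$ for $c_-$ and a forward solution $U_+$ for $c_+$. Minimize
$$U_-(q_1)+\sum_{i=1}^Md(q_i,q_i')+\sum_{i=1}^{M-1}d_i^R(q_i',q_{i+1})-U_+(q_M')$$
over $(q_i,q_i')\in\mathcal D_i$. Translate and concatenate the minimizing segments, and add calibrated half-orbits at both ends.

Let $R\to\infty$ along a subsequence. Near the $i$-th pair of marks, this curve converges to a passage through $\mathcal D_i$. Its solutions are the limits of $d_{i-1}^R(q_{i-1}',\cdot)$ and $-d_i^R(\cdot,q_{i+1})$, or $U_\pm$ at the two ends.

So for large $R$ we can slide each pair of marks along the curve into $\operatorname{int}\mathcal D_i$. This changes neither the integer translations nor the value of the functional. No constraint is now active, and the curve minimizes $\mathcal A$ locally with free time. It is therefore a trajectory of energy $E$. By (W1), its two ends converge to the Aubry sets. ∎

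### 4.3. The classes along the resonance are passable

**Proposition 13.** *If $h$ is regular, then for small $\delta$ and $\varepsilon$ the classes $c(\omega)$ of Lemmas 3 and 5 are passable, under the assumptions of Lemma 8.*

*Proof.* We first construct links in two situations. We then show that all other situations produce ties.

**Case (I).** The Mañé set meets the section inside a closed disc, which we lift to $\mathbb R^n$. Let $D_0$ be a thin slab over this disc, and put $\mathcal D=D_0\times D_0$.

The minimum set of the periodic function $U-U'$ is a union of Mañé orbits, so it meets $D_0$. We have $\Phi(q,q')\ge(U-U')(q')$. Hence every passage is a Mañé orbit through $D_0$. If the slab is thin, this orbit crosses the interior of the disc. So $\mathcal D$ links $c$ to itself.

**Case (III), when $\mathcal X$ has a bounded component.** Then $\mathcal X$ has a non-empty compact, relatively open subset $O$. For large $T$, let $\mathcal D$ be a small closed neighbourhood of
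$$\{(\gamma(-T),\gamma(T)):\gamma\in O\}.$$

Normalize $U'=U$ on $\mathcal T$. The total excess of a passage equals the minimum of $\Phi$ on $\mathcal D$. This minimum is at most $b$, as the orbits of $O$ show.

In the double cover, the past of the passage converges to $\mathcal T_0$. Otherwise $\mathcal T_1$ would be joined to $\mathcal T_0$ with small excess. Similarly its future converges to $\mathcal T_1$.

So the excess is exactly $b$, and the passage is an orbit of $\mathcal X$. It passes close to an orbit of $O$, and therefore belongs to $O$. Its points at the normalized times $\mp T$ then form a pair in $\operatorname{int}\mathcal D$.

**Infinitely many closed Mañé orbits.** Choose $\gamma_0,\dots,\gamma_N$ among them, with no two being mirror images. They have zero $c$-action, which is the minimum over closed curves.

By Lemmas 8 and 10, each action curve has a point lying on none of the others. Take bump functions at these points for $j\ge1$, and approximate them by polynomials $W_j$. The pairs $(\gamma_j,\gamma_0)$ give ties at all small scales. This contradicts regularity.

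**The remaining cases.** By Section 3.1 or Proposition 9, we can choose $N$ pairs of twins $(\gamma_j,\gamma_j')$. We arrange that $\gamma_j$ is neither equal to nor the mirror image of $\gamma_j'$, or of any orbit in an earlier pair. In case (II) all the orbits are mutually twins.

For $w\in C^1$, put
$$\ell_j(w)=\lim\Big(\int_{\gamma_j}w(I)\,dt-\int_{\gamma_j'}w(I)\,dt\Big),$$
where the integrals run between corresponding crossings far in the past and far in the future. By summability and (3), the limit exists and is continuous in the $C^1$ norm.

The action curve of $\gamma_j$ has an arc that avoids the actions of all the limit sets of our orbits. This follows from Lemma 8 in case (III), and from Lemma 10 in case (II). By Lemma 10, some point of this arc is not on the action curve of $\gamma_j'$ or of any orbit in an earlier pair.

Small bump functions at these points make the matrix of the $\ell_j$ triangular, with nonzero diagonal. Approximating them in $C^1$, we find $W$ such that $(\ell_j(W_i))$ is invertible.

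Let $Q$ be large, and in case (III) let it be the denominator of a convergent of $\rho$. By summability, at each end there is a crossing index between $Q$ and $2Q$ at which all corresponding crossings are within $O(1/Q)$ of each other. We now give all our curves the same endpoints.

- In case (II), we begin and end along one fixed orbit of the family. At the chosen crossings we jump onto $\gamma_j$ or $\gamma_j'$, and later back.
- In case (III), the chosen crossings are also within $O(1/Q)$ of the tori. Fix one point of $\mathcal T_0$ and one of $\mathcal T_1$ on the section. By Lemma 7 we join them, along the tori, to points near the chosen crossings. We use the same two connections for both members of a pair, and jump onto and off $\gamma_j$ or $\gamma_j'$.

The resulting curves have duration $O(Q)$ and a bounded number of jumps of size $O(1/Q)$. All their other pieces are calibrated by one function. By (2), their $c$-action is within $O(Q^{-2})$ of the infimum.

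The parts common to a pair cancel. So the matrix of the differences $[\gamma_j]-[\gamma_j']$ of the modified curves tends to $(\ell_j(W_i))$. For a fixed large $m$, we obtain a $(W,m)$-tie at a dyadic scale $s\asymp1/Q$, for infinitely many $Q$. This contradicts regularity. ∎

### 4.4. Results about global instability

*Proof of Theorem 2 and Theorem 1(a).* In each case we first find a continuous family $c(\omega)$, $\omega\in\mathcal J$, to which Proposition 13 applies.

For Theorem 2(b), use Lemma 3 with $V_2=0$, near any $h_*$.

For Theorem 2(a), fix $h_*$ and an irrational direction of $\Pi$. Let $V_1$ be a long Fourier truncation of $V-Z$, and let $\mathcal J$ be a short arc around that direction. A line with that direction is dense in a translate of the subtorus, so it does not consist of critical points. By compactness the same holds for all directions in $\mathcal J$. Lemma 3 applies.

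For Theorem 1(a), use Lemma 5, which applies near a dense set of $h_*$.

In all cases we obtain an open set $\mathcal V\subset\mathcal H$ on which the bound on $\varepsilon$ is uniform. The Aubry set of $c(\omega)$ lies in $\{I=I_h(\omega)+o(1)\}$. Fix $\varrho>0$. By Propositions 12 and 13 there is $\varepsilon_0$ such that, for every regular $h\in\mathcal V$ and every $0<\varepsilon<\varepsilon_0$, some trajectory of energy $E$ goes from $|I-I_h(\omega_-)|<\varrho$ to $|I-I_h(\omega_+)|<\varrho$.

The existence of such a trajectory is an open condition on $(h,\varepsilon)$. So the set of $h\in\mathcal V$ for which one exists for all $\varepsilon\in[1/j,\varepsilon_0/2]$ is open. It contains the regular $h$, so it is dense.

Intersecting over $j$ and over $\varrho=1/i$ gives a residual subset of $\mathcal V$. The sets $\mathcal V$ have dense union in $\mathcal H$, and the conclusion follows. ∎

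## 5. The case of coplanar harmonics

*Proof of Theorem 1(b).* The harmonics lie in a rational plane, and so does $\dot I$. Each trajectory therefore stays in a parallel affine plane of actions, where it is governed by a system with two degrees of freedom.

Fix $\ell>0$. If the section of $\{h\le E\}$ by this plane has diameter less than $\ell/2$, conservation of energy gives $|I(t)-I(0)|<\ell$ for small $\varepsilon$.

The other planes form a compact family. On them the curve $\{h=E\}$ is regular and has nonzero curvature, so the reduced systems are uniformly isoenergetically non-degenerate. Arnold's stability theorem for two degrees of freedom [A63] says that invariant tori then separate the energy level, and that $\sup_t|I(t)-I(0)|\to0$ uniformly as $\varepsilon\to0$. Hence $h$ does not diffuse. ∎
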